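\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Bad}{\mathbf{Bad}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title[Transversality of bounded orbits]{Transversality of bounded orbits of diagonal flows on $\SL_3(\RR)/\SL_3(\ZZ)$}
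\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Furstenberg's intersection conjecture for diagonal flows with distinct weights on $\SL_3(\RR)/\SL_3(\ZZ)$. It follows that for any $C\varepsilon^{-2}$ weights and their mirror images, the pairs which are badly approximable with constant $\varepsilon$ for all of them form a set of dimension zero. Thus Schmidt's conjecture fails to hold uniformly in the strongest sense, and the theorem of Einsiedler, Katok and Lindenstrauss on Littlewood's conjecture needs only finitely many rays of the diagonal group.
\end{abstract}

\maketitle

\section{Introduction}

For $(x,y)\in\RR^2$ and $0<\lambda<1$ put
$$c_\lambda(x,y):=\inf_{q\in\NN}\max\big\{q^\lambda\|qx\|,\ q^{1-\lambda}\|qy\|\big\},$$
where $\|\cdot\|$ is the distance to the nearest integer. The pairs with $c_\lambda(x,y)>0$ form the set $\Bad(\lambda,1-\lambda)$ of weighted badly approximable pairs. If $(x,y)$ violates Littlewood's conjecture, that is, if $c=\inf_q q\|qx\|\|qy\|$ is positive, then $c_\lambda(x,y)\ge\sqrt c$ for every $\lambda$. So Littlewood's conjecture would follow if two of these sets were disjoint.

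Schmidt \cite{Sc} conjectured that $\Bad(\frac13,\frac23)$ and $\Bad(\frac23,\frac13)$ do meet. This was proved by Badziahin, Pollington and Velani \cite{BPV}, and An \cite{An} showed that every countable intersection of the sets $\Bad(\lambda,1-\lambda)$ has full dimension. An, Guan and Kleinbock \cite{AGK} obtained the corresponding result for bounded orbits of countably many flows on the space of lattices. Higher dimensions were treated in \cite{BNY}, and C.\ Wu \cite{WuC} recently settled the conjectures of \cite{AGK} for all homogeneous spaces. In these results the constant is allowed to deteriorate from one weight to the next. At the other extreme, Einsiedler, Katok and Lindenstrauss \cite{EKL} proved that the exceptions to Littlewood's conjecture have dimension zero. Their argument uses invariance under the full diagonal group.

This leaves open what happens in between: how large can the constants $c_\lambda(x,y)$ be for several weights at once? We show that they obey a kind of Bessel inequality. Put
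$$\Sigma^+(x,y):=\sum_{1/2<\lambda<1}c_\lambda(x,y)^2,\qquad \Sigma^-(x,y):=\sum_{0<\lambda<1/2}c_\lambda(x,y)^2,$$
where the sums run over all real $\lambda$ in the given ranges, and write $t_+=\max\{t,0\}$.

\begin{theorem}\label{T:dioph}
There is an absolute constant $C$ such that for all $s^+,s^-\ge0$ the set
$$\big\{(x,y)\in\RR^2:\Sigma^+(x,y)\ge s^+,\ \Sigma^-(x,y)\ge s^-\big\}$$
has packing dimension at most $(1-s^+/C)_++(1-s^-/C)_+$. In particular, $\min\{\Sigma^+,\Sigma^-\}<C$ outside a set of packing, and hence Hausdorff, dimension zero.
\end{theorem}

The following is immediate.

\begin{corollary}\label{C:finite}
Let $\lambda_1,\lambda_2,\ldots\in(\frac12,1)$ be distinct, and put $m_i=\min\{c_{\lambda_i},c_{1-\lambda_i}\}$.
\begin{itemize}
\item[(i)] If $k\ge C\varepsilon^{-2}$, then the set where $m_1,\dots,m_k\ge\varepsilon$ has packing dimension zero.
\item[(ii)] If $\varepsilon_i>0$ and $\sum\varepsilon_i^2=\infty$, then $\liminf m_i/\varepsilon_i=0$ outside a set of packing dimension zero, which does not depend on $(\lambda_i)$ or $(\varepsilon_i)$.
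\end{itemize}
\end{corollary}

Part (i) contains the result of \cite{EKL} quoted above: to see that the pairs with $\inf_q q\|qx\|\|qy\|\ge c$ have dimension zero, $O(1/c)$ weights suffice. Our proof does not use any classification of invariant measures.

\medskip

Theorem \ref{T:dioph} comes from a statement about flows. Let
$$G=\SL_3(\RR),\quad\Gamma=\SL_3(\ZZ),\quad X=G/\Gamma,\quad U=\Bigg\{u_{x,y,z}=\begin{pmatrix}1&z&x\\&1&y\\&&1\end{pmatrix}\Bigg\}.$$
For $\frac12<\lambda<1$ we parametrize the flow with weights $(\lambda,1-\lambda)$ by the powers of
$$a_\lambda:=\diag(2^\lambda,2^{1-\lambda},2^{-1})^{1/(1+\lambda)}.$$
Then
\begin{equation}\label{E:conj}
a_\lambda u_{x,y,z}a_\lambda^{-1}=u_{2x,\,2^{1-p}y,\,2^pz},\qquad p=p(\lambda)=\frac{2\lambda-1}{1+\lambda}\in(0,\tfrac12),
\end{equation}
and $p(\lambda)$ is strictly increasing. Let $B$ be the unit ball of a right invariant Riemannian metric on $U$. For a compact set $K\subset X$, let $\mathcal N_n$ be the supremum over $\Lambda\in X$ of the least number of right translates of $a_\lambda^{-n}Ba_\lambda^n$ needed to cover
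$$\{u\in B:a_\lambda^tu\Lambda\in K\text{ for }t=0,\dots,n\}.$$
All logarithms are to base $2$. Since $\mathcal N_{n+n'}\le\mathcal N_n\mathcal N_{n'}$, we may define the \textsl{entropy defect}
$$\delta(\lambda,K):=2-\lim_{n\to\infty}\tfrac1n\log\mathcal N_n=2-\inf_n\tfrac1n\log\mathcal N_n\ \ge0.$$
It is the rate at which orbits escape from $K$. In the next two theorems $\lambda_1,\dots,\lambda_k\in(\frac12,1)$ are distinct, $K_1,\dots,K_k\subset X$ are arbitrary compact sets, and $\delta_i=\delta(\lambda_i,K_i)$.

\begin{theorem}\label{T:X}
The set of $\Lambda\in X$ such that $a_{\lambda_i}^t\Lambda\in K_i$ for all $i$ and all integers $t\ge0$ has upper box dimension at most $7+(1-\sum_i\delta_i)_+$.
\end{theorem}

Both results will be deduced from the following one.

\begin{theorem}\label{T:slice}
Let $\sigma>(1-\sum_i\delta_i)_+$. Then for all large $n$ and all $\Lambda_1,\dots,\Lambda_k\in X$, the set
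$$\big\{s\in[0,1):a_{\lambda_i}^tu_{s,0,0}\Lambda_i\in K_i\text{ for }1\le i\le k,\ t=0,\dots,n\big\}$$
meets at most $2^{\sigma n}$ dyadic intervals of length $2^{-n}$.
\end{theorem}

The exponent $1-\sum\delta_i$ is the one predicted by a first moment count for independent random $\Lambda_i$. The theorem says that no choice of the $\Lambda_i$ does better. For sets invariant under $\times2$ and $\times3$ the analogous statement is Furstenberg's intersection conjecture \cite{Fu}, proved by Shmerkin \cite{Sh} and M.\ Wu \cite{Wu1}; see \cite{CS,SU} for extensions. Here all the flows expand the slice at the same rate, so the irrational rotation that drives those proofs is absent. The flows differ only in directions transverse to the slice, and we exploit this by comparing nearby unstable leaves.

Several ingredients come from fractal geometry. We use Furstenberg's passage from a set to a stationary process \cite{Fu}, transverse entropies in the spirit of Ledrappier and Young \cite{LY}, and local entropy averages \cite{HS}. The idea of comparing projections in two nearby directions is taken from \cite{BHR,Wu2}, and that of treating the past and future of a stationary process as almost independent appears in \cite{JR}. The argument in \S\ref{S:iterate} adapts the proof of Hochman's inverse theorem \cite{Ho}, together with the resampling trick of \cite{Ta}.

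In \S\ref{S:2} we attach entropies to a hypothetical counterexample to Theorem \ref{T:slice}. In \S\ref{S:3} we state two lemmas and derive the theorem; the lemmas are proved in \S\S\ref{S:4}--\ref{S:5}. Theorems \ref{T:dioph} and \ref{T:X} are proved in \S\ref{S:6}, and \S\ref{S:7} lists what remains open.

\section{Preliminaries on entropy}\label{S:2}

In \S\S\ref{S:2}--\ref{S:5} we assume that Theorem \ref{T:slice} fails for some $\sigma>(1-\sum\delta_i)_+$. Implied constants may depend on $\sigma$, the $\lambda_i$ and the $K_i$. We write $H$ and $I$ for Shannon entropy and mutual information. We say that some data \textsl{essentially determine} a discrete random variable if it takes $O(1)$ values once the data are known. Its conditional entropy is then $O(1)$.

Put $a=(a_{\lambda_i})_i\in G^k$, $u(s)=(u_{s,0,0})_i\in G^k$, $K=\prod K_i$, $p_i=p(\lambda_i)$ and $p_0=\min p_i$. The group $W=U^k$ has coordinates $x_i,y_i,z_i$, with \textsl{exponents} $1,\,1-p_i,\,p_i$ by \eqref{E:conj}. The $2k$ exponents smaller than $1$ are distinct. The center $Z\cong\RR^k$ of $W$ has coordinates $x_i$ and contains $\Delta=\{u(s):s\in\RR\}$. By $O(B_n)$ we denote a set $a^{-n}\Omega a^n$ with $\Omega\subset W$ of size $O(1)$, or its image in a quotient of $W$. So $v\in O(B_n)$ means that each coordinate of $v$ of exponent $\chi$ is $O(2^{-\chi n})$.

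\subsection{A stationary process}

\begin{lemma}\label{L:process}
There is an ergodic stationary process $(h_t,b_t,\gamma_t)_{t\in\ZZ}$, with $h_t$ in a compact subset of $G^k$, $b_t\in\{0,1\}$ and $\gamma_t$ in a finite subset of $\Gamma^k$, having the following properties. If $g_t=u\big(\sum_{j\ge1}2^{-j}b_{t+j}\big)h_t$, and $\cL$ is generated by the variables $h_t,b_t,\gamma_t$ with $t\le0$, then
$$g_t=ag_{t-1}\gamma_t^{-1},\qquad g_t\Gamma^k\in K,\qquad H(b_1\mid\cL)\ge\sigma.$$
\end{lemma}

\begin{proof}
For infinitely many $n$ there are $\Lambda\in X^k$ and at least $2^{\sigma n}$ binary words of length $n$ whose dyadic intervals meet the set in Theorem \ref{T:slice}. If $b_1\dots b_t$ is a prefix of such a word, then $a^tu(\sum_{j\le t}2^{-j}b_j)\Lambda\in u([-1,0])K$. Choose a lift $h_t$ of this point in a fixed compact set, depending only on the prefix. Then $h_t=u(b_t)ah_{t-1}\gamma_t^{-1}$ with $\gamma_t$ in a fixed finite set. Choose the word and the time origin uniformly and independently, and take a weak limit as $n\to\infty$. The limit is stationary and satisfies the first two relations.

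Before the limit, the entropy of the next digit, given the time origin and the earlier digits, is at least $\sigma$. These data determine all earlier variables. So the bound persists in the limit when we condition on a finite partition of finitely many past coordinates with null boundaries, and hence when we condition on $\cL$. As the invariant $\sigma$-algebra is contained in $\cL$, it holds for some ergodic component.
\end{proof}

Put $F_n=(\gamma_1,\dots,\gamma_n)$ and $\beta_n=\gamma_n\cdots\gamma_1$, so that $g_n=a^ng_0\beta_n^{-1}$. Since $g_n$ is bounded, $\cL$ and any one component $\beta_n^{(i)}\in\Gamma$ essentially determine $b_1\dots b_n$. We claim that for any sets $\mathcal R_n\subset\Gamma$,
\begin{equation}\label{E:many}
\#\mathcal R_n\le2^{\sigma n/2}\quad\Longrightarrow\quad\PP\big(\beta_n^{(i)}\in\mathcal R_n\big)\to0.
\end{equation}
Indeed, let $\pi_t$ be the conditional probability of the actual digit $b_t$ given the variables up to time $t-1$. By the ergodic theorem, $\pi_1\cdots\pi_n\le2^{-3\sigma n/4}$ with probability tending to $1$. Given $\cL$, any one word occurs together with this inequality with probability at most $2^{-3\sigma n/4}$. This gives \eqref{E:many}.

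\subsection{The past and the future}

Let $\Pi_t=Wg_t\in W\backslash G^k$, and let $\cP$ be generated by $\Pi_0$ and $(\gamma_t)_{t\le0}$. Then $\cP\subset\cL$. Since $\Pi_t=a\Pi_{t-1}\gamma_t^{-1}$, the shift of $\cP$ by $t\ge0$ is $\cP_t=\cP\vee F_t$.

\begin{lemma}\label{L:indep}
$I(F_n;\cP)=o(n)$.
\end{lemma}

\begin{proof}
Let $\cG_t$ be generated by $(\gamma_l)_{l\le t}$. For a stationary process with finitely many values, $I(F_n;\cG_0)=o(n)$. It remains to show that $\Pi_0$ and $F_n$ are independent given $\cG_0$.

If two sample points $g_0,\tilde g_0$ have the same $(\gamma_l)_{l\le0}$, then $a^{-t}\tilde g_0g_0^{-1}a^t$ is bounded for $t\ge0$, so $\tilde g_0g_0^{-1}$ is upper triangular. Using a bounded Borel section over the flag variety, we can therefore write $\Pi_t=d_t\Pi_t^*$, where $\Pi_t^*$ is $\cG_t$-measurable and $d_t$ is a bounded diagonal element, both stationary. The ratio $d_td_{t-1}^{-1}$ is $\cG_t$-measurable. Let $\xi$ be independent of the process and uniform in a small neighborhood of $1$ in the diagonal group. Then
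$$I(\xi d_0;F_n\mid\cG_0)=\sum_{t=1}^nI(\xi d_{t-1};\gamma_t\mid\cG_{t-1})=nI(\xi d_0;\gamma_1\mid\cG_0).$$
The left side is at most $I(\xi d_0;d_0)<\infty$ for all $n$, so it vanishes. Now shrink the neighborhood to a point.
\end{proof}

\subsection{Transverse entropies}\label{S:tubes}

Write $g_0=w\,\pi(\Pi_0)$, where $\pi$ is a Borel section of $W\backslash G^k$ which is bounded on compact sets. Then $w\in W$ is bounded. Call a connected subgroup $N\subset W$ \textsl{admissible} if it is normalized by $a$ and either $N\subset Z$ or $N\supset Z$. Such a group is normal. Let $\chi(N)$ be the sum of its exponents, so that $\chi(\Delta)=1$ and $\chi(W)=2k$.

Partition $W/N$ into the Voronoi cells of a maximal $1$-separated set for the quotient metric. For $\xi\in W/N$, let $\xi_n$ be the cell containing $a^n\xi a^{-n}$. Thus $\xi_n$ records $\xi$ up to left multiplication by $O(B_n)$. Put $w_n^N=(wN)_n$. The following hold uniformly in $N\subset N'$ and $l\le n$.
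\begin{itemize}
\item[(T1)] $\cP_n$ essentially determines $w_n^N$, and $w_n^N$ essentially determines $w_l^{N'}$.
\item[(T2)] Given $\cP_t$, the variable $w_{t+n}^N$ and the shift of $w_n^N$ by $t$ essentially determine each other.
\item[(T3)] Given $w_l^N$ and $w_n^{N'}$, the variable $w_n^N$ takes $O\big(2^{(\chi(N')-\chi(N))(n-l)}\big)$ values.
\end{itemize}
Indeed, sample points with the same $\cP_n$ satisfy $\tilde ww^{-1}=a^{-n}\tilde g_ng_n^{-1}a^n\in O(B_n)$. The shift of $w$ by $t$ is $a^twa^{-t}$ multiplied on the right by a $\cP_t$-measurable element. Finally, (T3) is a volume count in $N'/N$.

For any $\sigma$-algebra $\cG\supset\cP_l$ on an extension of the probability space, the chain rule and (T1) give
\begin{equation}\label{E:average}
H(w_m^N\mid\cG)\ge\frac1T\sum_{t=l}^{m-T}H(w_{t+T}^N\mid\cG,F_t)-O\Big(\frac mT+1\Big).
\end{equation}
To see this, sum over each residue class of $t$ modulo $T$ and average. The same holds for each conditional law given $\cG$.

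Let $\phi_T^N$ be the entropy of the conditional law of $w_T^N$ given $\cP$. This is a bounded random variable; let $\phi_T^N(t)$ be its shift by $t$. By (T1) and (T2), $\EE\phi_T^N$ is superadditive up to a constant. So we can define
$$\alpha_N:=\lim_{T\to\infty}\tfrac1T\EE\phi_T^N.$$
We write $\alpha_1$ and $w^1_n$ when $N$ is trivial.

\begin{lemma}\label{L:local}
\begin{itemize}
\item[(i)] $\phi_n^N/n\to\alpha_N$ in $L^1$.
\item[(ii)] If $\alpha_N>\alpha$ for all $N$ in a compact family of admissible groups, then for some $c>0$ we have $\PP\big(\inf_N\phi_n^N\ge(\alpha+c)n\big)\to1$.
\item[(iii)] Suppose that for infinitely many $n$ we are given, on an extension of the probability space, a $\sigma$-algebra $\cD\supset\cP$ with $I(F_n;\cD)=o(n)$ and an event $\cE\in\cD$ with probability bounded below. Let $H_\cE$ denote entropy conditioned on $\cE$. Then, uniformly in $l\le m\le n$, both $H_\cE(w_m^N\mid\cD,F_l)$ and $H_\cE(w_m^N\mid\cD,w_l^N)$ equal $\alpha_N(m-l)+o(n)$.
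\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{E:average} and (T2),
$$\phi_n^N\ge\frac1T\sum_{t=0}^{n-T}\EE\big[\phi_T^N(t)\mid\cP\big]-O\Big(\frac nT+1\Big).$$
The ergodic theorem shows that $(\alpha_N-\phi_n^N/n)_+\to0$ in $L^1$. As the mean of $\phi_n^N/n$ tends to $\alpha_N$, (i) follows. For fixed $T$ and $N_0$ we have $\phi_T^N=\phi_T^{N_0}+O(1)$ for all $N$ in a neighborhood of $N_0$. So the same inequality gives (ii) near each $N_0$, and compactness gives (ii).

For (iii), note that $\sum_{t\le n-T}I(F_{t+T};\cD\mid\cP_t)=o(n)$ for fixed $T$. By Pinsker's inequality, the laws of $F_{t+T}$ given $\cD\vee F_t$ and given $\cP_t$ are $o(1)$-close in total variation, on average over $t$ and the sample point. By (T1), (T2), \eqref{E:average} and the ergodic theorem, letting $T\to\infty$ after $n$, we obtain
$$\PP(\cE)H_\cE(w_m^N\mid\cD,F_l)\ge\PP(\cE)\alpha_N(m-l)-o(n),$$
and the same for the complement of $\cE$. For $l=0$ the two left sides add up to $H(w_m^N\mid\cD)\le\alpha_Nm+o(n)$. Hence $H_\cE(w_m^N\mid\cD)=\alpha_Nm+o(n)$, and so $H_\cE(w_m^N\mid\cD,w_l^N)=\alpha_N(m-l)+o(n)$. By (T1), this is also an upper bound for $H_\cE(w_m^N\mid\cD,F_l)$.
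\end{proof}

\section{Proof of Theorem \ref{T:slice}}\label{S:3}

The coset $w\Delta$ is $\cL$-measurable, and $\cL$ and $w_n^1$ essentially determine $b_1\dots b_n$. Hence $H(w_n^1\mid\cP)\ge H(w_n^\Delta\mid\cP)+\sigma n-O(1)$. On the other hand, given $\cP$, the $i$-th component of $w$ lies in a bounded set of points whose orbits stay in $K_i$. Therefore
\begin{equation}\label{E:sandwich}
\alpha_\Delta+\sigma\le\alpha_1\le\sum_{i=1}^k(2-\delta_i).
\end{equation}
Our aim is to show that $\alpha_\Delta$ takes the largest possible value $2k-1$.

The first lemma concerns a single factor. Let $g\in G$ be the $i$-th component of $g_0$. For $j=1,2,3$, let $P_j=g^{-1}\RR e_j$, a point of the projective plane, and let $\ell_j$ be the line on which the $j$-th row of $g$ vanishes. Thus $P_j\in\ell_{j'}$ when $j\ne j'$. For a point or line $Y$, let $[Y]_m$ be its cell in a partition into sets comparable to balls of radius $2^{-m}$.

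\begin{lemma}\label{L:main1}
There is $c>0$ such that for $Y\in\{P_2,\ell_2\}$ and $m\le p_0n$,
$$H([Y]_m\mid\cP)\ge cm-o(n),\qquad H([Y]_m\mid F_n)\ge cm-o(n).$$
\end{lemma}

Given $\cP$, the point $P_2$ is a Lipschitz function of the coordinate $z_i$ of $w$. So Lemma \ref{L:main1} implies that
\begin{equation}\label{E:slow}
\alpha_{N_i}>0,\qquad\text{where }N_i=\{z_i=0\}\subset W.
\end{equation}

By (T3), $\alpha_N+\chi(N)$ does not decrease when $N$ grows. Call an admissible group $N\supset\Delta$ \textsl{saturated} if $\alpha_N+\chi(N)=\alpha_\Delta+1$. Call it \textsl{fast} if $N\subset Z$, or if $N\supset Z$ and every exponent of $N$ exceeds every exponent of $W/N$. For a fast $N\ne W$, let $\chi$ be the largest exponent of $W/N$, and let $V\subset W/N$ be the corresponding eigenspace. It is central: either $V=Z/N$ and $\chi=1$, or $N\supset Z$ and $V$ is one of the axes $y_i,z_i$. For a line $E\subset V$, its preimage $NE$ in $W$ is again fast.

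\begin{lemma}\label{L:main2}
If $N\ne W$ is fast and saturated, then $NE$ is saturated for some line $E\subset V$.
\end{lemma}

These two lemmas are proved in the next two sections.

\begin{proof}[Proof of Theorem \ref{T:slice}]
The group $\Delta$ is fast and saturated. Applying Lemma \ref{L:main2} repeatedly, we find that $W$ is saturated. Since $\alpha_W=0$, this means that $\alpha_\Delta=2k-1$. Then \eqref{E:sandwich} gives $\sigma\le1-\sum\delta_i$, contrary to the choice of $\sigma$.
\end{proof}

\section{Proof of Lemma \ref{L:main1}}\label{S:4}

In this section $g_t$, $a$ and $\beta_t$ denote $i$-th components. We will use that no eigenvalue of $a$ equals $1$, and that the lattices $g_t\ZZ^3$ and their duals have no short nonzero vectors.

\begin{lemma}\label{L:spread}
There is $\theta>0$ with the following property. Let $Y$ be any of the $P_j$ or $\ell_j$, and let $n$ be large. Then $Y$ lies in any given union of at most $2^{\theta n}$ balls of radius $2^{-n}$ with probability less than $1/4$.
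\end{lemma}

\begin{proof}
We treat $Y=P_j$; for lines, pass to inverse transposes. Note that $Y(g_t)=\beta_tY(g_0)$. Let $l=\lfloor n/M\rfloor$, where $M$ is a large constant, and take $\theta=\sigma/(10M)$. Below, $C$ denotes constants independent of $M$.

Suppose that for infinitely many $n$ some such union has probability at least $1/4$. By inclusion-exclusion among the times $0,l,\dots,4l$, there is $t\in[l,4l]$ such that $Y(g_0)$ and $Y(g_t)$ both lie in the union with probability at least $1/40$. For two of the balls $D,D'$, consider the set of $\gamma\in\Gamma$ with $\|\gamma\|\le2^{Cl}$ and $\gamma D\cap D'\ne\varnothing$. Call the pair \textsl{rich} if this set has more than $2^{\sigma l/4}$ elements. The other pairs account for at most $2^{\sigma l/2}$ elements in total. So by \eqref{E:many}, with probability at least $1/50$ the point $Y(g_0)$ lies in the first ball of a rich pair.

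Let $v$ be a unit vector spanning such a point. Taking quotients, we obtain more than $2^{\sigma l/4}$ elements $\gamma\in\Gamma$ with $\|\gamma\|\le2^{Cl}$ and $\|\gamma v-\vartheta_\gamma v\|\le2^{Cl-n}$ for some $\vartheta_\gamma\in\RR$. We claim that there is a nonzero integral row vector $f$ with
\begin{equation}\label{E:covector}
\|f\|\le2^{Cl},\qquad|fv|\le2^{Cl-n/3}.
\end{equation}
If two of these elements $\gamma,\gamma'$ do not commute, take a row of $\gamma\gamma'-\gamma'\gamma$. Suppose next that one of them, $\gamma\ne1$, has characteristic polynomial reducible over $\QQ$. Some monic irreducible factor $\psi$, of degree $1$ or $2$, satisfies $|\psi(\vartheta_\gamma)|\le2^{Cl-n/3}$. We have $\psi(\gamma)\ne0$, because $\gamma$ is not a scalar and $\QQ^3$ is not a vector space over a quadratic field. So we can take a row of $\psi(\gamma)$. In the remaining case all the $\gamma$ are units of one cubic field, with conjugates at most $2^{Cl}$ in modulus. The logarithmic embeddings of units are separated by an absolute constant, by Northcott's theorem. So there are only $O(l^2)$ such units, and this case cannot occur.

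Thus \eqref{E:covector} is solvable with probability at least $1/50$. Consider the times $0,M_1l,\dots,50M_1l$, where $M_1$ is a large constant independent of $M$. Some sample point has a solution at two of these times. After a shift, we have a solution $f$ for $Y(g_0)$ and a solution $f'$ for $Y(g_t)$, with $M_1l\le t\le50M_1l$.

Suppose that $f$ and $f'\beta_t$ are parallel, and let $f_0$ be a primitive vector on their line. The dual lattice vector $f_0g_0^{-1}a^{-s}$ has length at most $2^{Cl}$ at $s=0$ and at $s=t$. Each of its coordinates is a nonconstant exponential in $s$. So at $s=\lfloor t/2\rfloor$ its length is at most $2^{Cl-ct}$ for some $c>0$, which is impossible if $M_1$ is large.

Otherwise their cross product is a nonzero vector $e\in\ZZ^3$ with $\|e\|\le2^{Cl}$ and $\|e\times v\|\le2^{Cl-n/3}$, where $C$ now depends on $M_1$. So $g_0e$ lies within $2^{Cl-n/3}$ of $\RR e_j$. Apply $a^{\pm M_2l}$, with the sign chosen to contract this axis. If $M_2$ and then $M$ are large, we get nonzero vectors of the lattices $g_{\pm M_2l}\ZZ^3$ that tend to $0$. This is a contradiction.
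\end{proof}

\begin{lemma}\label{L:incid}
There is $c>0$ such that $I([P_j]_m;[\ell_{j'}]_m)\ge cm$ for $j\ne j'$ and large $m$.
\end{lemma}

\begin{proof}
Identify each cell with one of its points. Call a value of $[P_j]_m$ \textsl{light} if $[P_j]_m$ lies within $2^{-m/2}$ of it with probability at most $2^{-\theta m/4}$, and likewise for $[\ell_{j'}]_m$. The other values are covered by $O(2^{\theta m/4})$ balls of radius $O(2^{-m/2})$. Let $\mathcal I$ be the set of pairs of light values that are incident up to $O(2^{-m})$. By Lemma \ref{L:spread}, $\mathcal I$ has probability at least $1/2$ under the joint law.

Let $\eta$ be its probability under the product of the marginals. By the Cauchy--Schwarz inequality, $\eta^2$ is at most the probability that two independent points each form a pair in $\mathcal I$ with an independent line. In that event, either the points are within $2^{-m/2}$ of each other, or they determine the line up to $O(2^{-m/2})$. Hence $\eta^2=O(2^{-\theta m/4})$. The mutual information is the relative entropy of the two laws, so it is at least $\frac12\log(1/\eta)-1$.
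\end{proof}

\begin{proof}[Proof of Lemma \ref{L:main1}]
The point $P_1$ and the line $\ell_3$ are $\cP$-measurable. If two sample points have the same $F_n$, then $\tilde g_0g_0^{-1}=a^{-n}\tilde g_ng_n^{-1}a^n$ is bounded and its entries above the diagonal are $O(2^{-p_0n})$. So $F_n$ essentially determines $[P_3]_m$ and $[\ell_1]_m$. Each $Y\in\{P_2,\ell_2\}$ is incident to some $Y^-\in\{\ell_3,P_1\}$ and to some $Y^+\in\{\ell_1,P_3\}$. We get
\begin{align*}
I([Y]_m;[Y^+]_m)&\le I(\cP;F_n)+H([Y]_m\mid\cP)+O(1),\\
I([Y]_m;[Y^-]_m)&\le I(\cP;F_n)+H([Y]_m\mid F_n).
\end{align*}
Now apply Lemmas \ref{L:indep} and \ref{L:incid}.
\end{proof}

\section{Proof of Lemma \ref{L:main2}}\label{S:5}

Let $N\ne W$ be fast and saturated, and put $\alpha=\alpha_N$ and $L=N\cap Z$. Then $L$ is saturated as well. We distinguish \textbf{Case (1)}, where $N=L\ne Z$, from \textbf{Case (2)}, where $L=Z$.

Suppose that no $NE$ is saturated, so that $\alpha_{NE}+\chi>\alpha$ for all lines $E\subset V$. By Lemma \ref{L:local}(i),(ii), there is $c_0>0$ such that
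\begin{equation}\label{E:gain}
\psi_T:=\inf_E\phi_T^{NE}+\chi T-\phi_T^N\quad\text{satisfies}\quad\PP(\psi_T\ge c_0T)\to1.
\end{equation}
We will show that the law of $wN$ is nearly invariant under many translations in $V$, and that this contradicts \eqref{E:gain}.

Let $n$ be large and $j=\lfloor p_0n/2\rfloor$. Fix $\kappa_1>0$ so small that, for large $n$,
\begin{equation}\label{E:kappa}
2\kappa_1n\le p_0j,\qquad\chi'(j+2\kappa_1n)\le\chi j\quad\text{for every exponent }\chi'<\chi.
\end{equation}
Further small constants $\kappa<\kappa'<\kappa_1$ are chosen below.

\subsection{Two nearby leaves}

Let $\Theta$ be the cell of $\Pi_0$ in a partition into sets of diameter $2^{-\kappa n}$, with $H(\Theta)=O(\kappa n)$. Take two copies of the process which have the same $(F_n,\Theta)$ and are independent given it. We mark the second copy with a prime, and put $\cD=\cP\vee\cP'$. By conditional independence and Lemma \ref{L:indep},
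$$I(F_n;\cD)\le I(F_n;\Theta)+2I(F_n;\cP\mid\Theta)\le2I(F_n;\cP)=o(n).$$
So Lemma \ref{L:local}(iii) applies to either copy, and it still applies if we adjoin one event to $\cD$.

The entries of $g_0g_0'^{-1}$ above the diagonal are those of an element of $O(B_n)$, and the two copies share $\Theta$. Hence $g_0g_0'^{-1}=1+O(2^{-\kappa n})$, and the LU decomposition gives
$$g_0=rg'',\qquad r=1+O(2^{-\kappa n})\text{ lower triangular},\qquad g''\in O(B_n)g_0'\subset\Pi_0'.$$
Write $r^i$ for the components of $r$, and put $\rho_i=r^i_{33}/r^i_{11}$.

We claim that if $\kappa$ is small compared with $\kappa'$, then for every $i$ each of the events
\begin{equation}\label{E:offset}
|r^i_{21}|\ge2^{-\kappa'n},\qquad|r^i_{32}|\ge2^{-\kappa'n}
\end{equation}
has probability bounded below. Let $m=\lfloor\kappa'n/2\rfloor$ and $Y\in\{\ell_2,P_2\}$. By Lemma \ref{L:main1}, $H([Y]_m\mid F_n,\Theta)\ge cm/2$. As $Y$ and $Y'$ are conditionally independent, $\dist(Y,Y')>2^{-m}$ with probability bounded below. The claim follows, since
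$$\dist(\ell_2,\ell_2')=O(|r^i_{21}|+2^{-p_0n}),\qquad\dist(P_2,P_2')=O(|r^i_{32}|+2^{-p_0n}).$$

Now take two sample points of the coupled process with the same $\Pi_0$ and $\Pi_0'$, and mark the second with a tilde. Then $\tilde g_0=vg_0$ and $\tilde g''=v'g''$, where $v,v'\in W$ and $vr=\tilde rv'$. In each factor write $v=u_{x,y,z}$, $v'=u_{x',y',z'}$, $q=r^{-1}$ and $\hat x=x-yz$. Comparing the first rows of $vr$ and $\tilde rv'$, and the last columns of their inverses, we find
\begin{equation}\label{E:holonomy}
\begin{gathered}
\tilde r_{11}=r_{11}+r_{21}z+r_{31}x,\qquad\tilde r_{33}^{-1}=q_{33}-q_{32}y-q_{31}\hat x,\\
x'=r_{33}x/\tilde r_{11},\qquad z'=(r_{22}z+r_{32}x)/\tilde r_{11},\qquad y'=\tilde r_{33}(q_{22}y+q_{21}\hat x).
\end{gathered}
\end{equation}
Accordingly, define a random linear map $M:L\to V$ by
$$M\zeta=\begin{cases}(\rho_i\zeta_i)_i\bmod L&\text{in Case (1)},\\ r^i_{32}\zeta_i&\text{in Case (2), if $V$ is the axis $z_i$},\\-r^i_{21}\zeta_i&\text{in Case (2), if $V$ is the axis $y_i$}.\end{cases}$$
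In all cases $\|M\|=O(2^{-\kappa n})$. The next lemma uses that the weights are distinct.

\begin{lemma}\label{L:M}
If $\kappa'$ and then $\kappa$ are small enough, the event $\|M\|\ge2^{-\kappa_1n}$ has probability bounded below.
\end{lemma}

\begin{proof}
In Case (2) this follows from \eqref{E:offset}. In Case (1), choose a nonzero $\nu\in\RR^k$ orthogonal to $L$, and put $f=\sum\nu_i\rho_i$. Since $(1,\dots,1)\in L$, we have $f=O(\|M\|)$. Let $i$ be the index with $\nu_i\ne0$ for which $p_i$ is smallest. Choose $p'\in(p_i,2p_i]$ not exceeding any other exponent of the factors in the support of $\nu$. By \eqref{E:offset}, it suffices to show that the event
$$\cE_0=\big\{|r^i_{21}|\ge2^{-\kappa'n},\ \|M\|<2^{-\kappa_1n}\big\}$$
has probability tending to $0$.

Let $l=\lfloor\kappa_1n\rfloor$. For two sample points in $\cE_0$ with the same $\cD$ and $F_l$ we have $v\in O(B_l)$. So \eqref{E:holonomy} gives
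$$\tilde f-f=-\nu_i\rho_i\frac{r^i_{21}}{r^i_{11}}\,z_i+O(2^{-p'l}).$$
Both $f$ and $\tilde f$ are $O(2^{-l})$. Hence $z_i=O(2^{\kappa'n-p'l})=O(2^{-p_il-\kappa'n})$, provided that $2\kappa'\le(p'-p_i)\kappa_1$. Thus, on $\cE_0$, the data $\cD$ and $F_l$ essentially determine $w^{N_i}_{l+\lfloor\kappa'n\rfloor}$. By \eqref{E:slow} and Lemma \ref{L:local}(iii), $\PP(\cE_0)$ cannot be bounded below along any subsequence.
\end{proof}

\subsection{The drift}

Put $d=\lfloor p_0\kappa n\rfloor$. By Lemma \ref{L:M} and pigeonholing, there is a number $\tau$ with $2^{-\kappa_1n}\le\tau=O(2^{-\kappa n})$ such that the event
$$\cE=\big\{\tau2^{-\sigma\chi d/2}\le\|M\|\le\tau\big\}$$
has probability bounded below. We adjoin $\cE$ to $\cD$, and from now on all laws and entropies are conditioned on $\cE$. Let
$$m=\big\lfloor(j+\log(1/\tau))/\chi\big\rfloor,\qquad m'=m+d.$$
Then $2^{-\chi m}\asymp\tau2^{-j}$, $m\ge j+\kappa n-O(1)$, $\chi m'\le j+2\kappa_1n$ and $m'\le n$.

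Choose a \textsl{reference} sample point which has the same $\cD$, $F_j$ and $w_m^N$ as the actual one, and is independent of it given these data. Let $\cC$ be generated by these data and the reference point. Adjoining the reference point changes no conditional entropy of the actual point.

We apply \eqref{E:holonomy} with the reference point as the first point and the actual point as the second; thus $r$ and $M$ now refer to the reference point. We have
$$v\in O(B_j),\qquad vN\in O(B_m).$$
Given $\cC$ and for $t\le n$, the cell $(vN)_t$ and $w_t^N$ essentially determine each other, and so do $(v'N)_t$ and $w_t'^N$. Let $\zeta$ be the orthogonal projection to $L$ of the vector $(x_i)_i$ of coordinates of $v$, and put
$$S=M\zeta\in V,\qquad\text{so that}\quad\|S\|=O(2^{-\chi m}).$$
We regard $V$ as a subgroup of $W/N$, and write $e^S$ for $S$ in products.

\begin{lemma}\label{L:drift}
$v'N\in O(B_{m'})\,(vN)\,e^S$.
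\end{lemma}

\begin{proof}
Put $\epsilon=2^{-\kappa n}$. By \eqref{E:holonomy}, in each factor
\begin{gather*}
z'=z+r_{32}x+O(\epsilon|z|+\epsilon|r_{32}x|),\qquad y'=y-r_{21}x+O(\epsilon|y|+\epsilon|r_{21}x|),\\
x'=\rho x\big(1+O(|x|+|z|)\big).
\end{gather*}
A coordinate of $vN$ of exponent $\chi'<\chi$ therefore changes by $O(\epsilon2^{-\chi'm}+2^{-j})$. This is $O(2^{-\chi'm'})$, by \eqref{E:kappa} and because $d\le\kappa n$.

In Case (2) the coordinate of $V$ changes by $S+O(\epsilon2^{-\chi m})$. Since $W/N$ is abelian, we are done.

In Case (1) we have $(x_i)_i=\zeta+O(2^{-m})$. So modulo $L$,
$$(x_i'-x_i)_i=S+O(\epsilon2^{-m}+2^{-j-p_0j})=S+O(2^{-m'}).$$
The central coordinate of $v'v^{-1}$ is $x'-x-(z'-z)y$ in each factor. The last term is $O(\epsilon2^{-m}+2^{-j-m/2})=O(2^{-m'})$, which completes the proof.
\end{proof}

Put $A=(vN)_{m'}$ and $A'=(v'N)_{m'}$. Let $S^{(t)}$ be the dyadic cube in $V$ of side $2^{-\lfloor\chi t\rfloor}$ containing $S$, and let $[S]=S^{(m')}$.

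\begin{lemma}\label{L:info}
We have
\begin{gather}
H(A\mid\cC)\le\alpha d+o(n),\label{E:upper}\\
I(A;[S]\mid\cC)=o(n),\qquad I(A';[S]\mid\cC)=o(n),\label{E:mutual}\\
H([S]\mid\cC)\ge\sigma\chi d/2-o(n).\label{E:Sent}
\end{gather}
\end{lemma}

\begin{proof}
The $\sigma$-algebra $\cC$ determines $w_m^N$. By Lemma \ref{L:drift}, it essentially determines $w_m'^N$. So Lemma \ref{L:local}(iii) gives \eqref{E:upper}, and the same bound for $A'$. By (T1), the same lemma shows that $H(A\mid\cC,F_m)$ and $H(A'\mid\cC,F_m)$ equal $\alpha d+o(n)$. Hence $I(A;F_m\mid\cC)$ and $I(A';F_m\mid\cC)$ are $o(n)$.

Multiplying $v$ on the left by an element of $O(B_m)$ changes $x_i$ by
$$O\big(2^{-m}+2^{-p_im-(1-p_i)j}\big)=O(2^{-j-d}).$$
So it changes $S$ by $O(2^{-\chi m'})$. Thus $\cC$ and $F_m$ essentially determine $[S]$, and \eqref{E:mutual} follows.

Let $j'=j+\lfloor\chi d\rfloor\le m$. By the chain rule, (T1) and Lemma \ref{L:local}(iii),
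\begin{align*}
H(w^1_{j'}\mid\cC,w_m^L)&\ge H(w^1_{j'}\mid\cD,F_j)+H(w_m^L\mid\cD,F_{j'})-H(w_m^L\mid\cD,F_j)-O(1)\\
&=(\alpha_1-\alpha_L)\chi d+o(n)\ \ge\ (\dim L-1+\sigma)\chi d-o(n).
\end{align*}
In the last step we used \eqref{E:sandwich} and the saturation of $L$.

On the other hand, consider two sample points with the same $\cC$, $w_m^L$ and $[S]$. They differ by an element of $O(B_m)$ times some $\zeta_0\in L$ with $\|\zeta_0\|=O(2^{-j})$. By the previous paragraph, $\|M\zeta_0\|=O(2^{-\chi m'})$. The lower bound on $\|M\|$ confines $\zeta_0$ to within $O(2^{-j'+\sigma\chi d/2})$ of a fixed hyperplane of $L$. Therefore
$$H(w^1_{j'}\mid\cC,w_m^L,[S])\le(\dim L-1+\sigma/2)\chi d+O(1).$$
Subtracting gives \eqref{E:Sent}.
\end{proof}

\subsection{Iterating the drift}\label{S:iterate}

Fix a large integer $T$, then a much larger integer $J$, and let $R=2\lceil2^{2\chi J}\rceil$. Unmarked implied constants will not depend on $T$ or $J$; the terms $o(\cdot)$ may.

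Given $\cC$, construct a Markov chain of sample points $\omega_0,\dots,\omega_R$, starting from the conditional law. For odd $l$, draw $\omega_l$ from the conditional law given $A=A(\omega_{l-1})$. For even $l$, draw it given $A'=A'(\omega_{l-1})$. All the $\omega_l$ have the same law. Put
$$S_l=S(\omega_l),\qquad\Sigma=\sum_{l=1}^R(-1)^{l+1}S_l,\qquad Y=w(\omega_0)N\cdot e^\Sigma\in W/N.$$
By Lemma \ref{L:drift} and the centrality of $V$, the points $w(\omega_R)N$ and $Y$ differ by an element of $O_R(B_{m'})$. So \eqref{E:upper} gives
\begin{equation}\label{E:Yupper}
H(Y_{m'}\mid\cC)\le\alpha d+o(n).
\end{equation}
We now bound this entropy from below. The chain rule gives
\begin{equation}\label{E:Ychain}
H(Y_{m'}\mid\cC)\ge\frac1T\sum_{t=m}^{m'-T-3J}H(Y_{t+T}\mid Y_t,\cC)-O\Big(\frac dT\Big).
\end{equation}

\medskip
\textbf{Step 1: local independence.} By the Markov property and \eqref{E:mutual}, we have $I([S_l];\omega_0,\dots,\omega_{l-1}\mid\cC)=o(n)$. For $m\le t\le m'-J$ put
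$$\mathsf X_t=\big(F_t(\omega_0),S_1^{(t+J)},\dots,S_R^{(t+J)}\big).$$
Let $\mathsf C_t$ be the sum of the entropies of the $R+1$ entries of $\mathsf X_t$ minus their joint entropy, all given $\cC$. Then $0\le\mathsf C_t=o(n)$ uniformly in $t$.

Let $T'=T+2J$. The difference $\mathsf C_{t+T'}-\mathsf C_t$ is the expected relative entropy between two laws of $\mathsf X_{t+T'}$. The first is its conditional law given $(\cC,\mathsf X_t)$. In the second, the entries are independent, and each is conditioned on $\cC$ and on its own value at time $t$. The sum of these differences over $t$ is $o(n)$. So, on average, the two laws are $o(1)$-close in total variation.

As in the proof of Lemma \ref{L:local}(iii), the law of $F_{t+T'}(\omega_0)$ given $(\cC,F_t)$ is also close, on average, to its law given $\cP_t$. Here we use that $\cD$ and $F_m$ essentially determine $w_m^N$.

Given $(\cC,\mathsf X_t)$, define the \textsl{product model} as follows. The point $w(\omega_0)$ has its conditional law given $\cP_t$, each $S_l$ has its conditional law given $(\cC,S_l^{(t+J)})$, and they are all independent. Write $H^*$ and $\EE^*$ for entropy and expectation in this model. In either model $\mathsf X_{t+T'}$ takes $O_{T,J}(1)$ values. It essentially determines $Y_{t+T}$ and $Y_t$, because $R\,2^{-3\chi J}=O(1)$. Also,
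$$H(Y_{t+T}\mid Y_t,\cC)\ge H(Y_{t+T}\mid\cC,\mathsf X_t)-H(Y_t\mid\cC,\mathsf X_t).$$
We conclude that, up to an error which is $o(1)$ on average over $t$,
\begin{equation}\label{E:model}
H(Y_{t+T}\mid Y_t,\cC)\ge\EE\big[H^*(Y_{t+T})-H^*(Y_t)\big]-O(1).
\end{equation}

\medskip
\textbf{Step 2: the variance.} Let $\mathsf v_t$ be the trace of the covariance of $2^{\chi t}S$ given $(\cC,S^{(t)})$. It is $O(1)$. For any $T_1$, the usual bound for entropy in terms of variance gives
$$H(S^{(t+T_1)}\mid S^{(t)},\cC)\le\tfrac k2\log\big(1+2^{2\chi T_1}\EE\mathsf v_t\big)+O(1).$$
Take $T_1$ to be a large constant and sum over $t$. By \eqref{E:Sent} and concavity, the average of $\EE\mathsf v_t$ over $m\le t\le m'$ is at least some $v_0>0$.

In the product model, $\Sigma^*=2^{\chi t}(\Sigma-\EE^*\Sigma)$ is a sum of $R$ independent centered vectors of length $O(2^{-\chi J})$, and
$$\EE^*\|\Sigma^*\|^2=2^{-2\chi J}\sum_{l=1}^R\mathsf v_{t+J}(\omega_l)=O(1).$$
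Call $t$ \textsl{good} for the chain if this quantity is at least $v_0/2$. Its average over $t$ and the chain is at least $v_0$. So the average over $t$ of the probability that $t$ is good is at least some $\vartheta>0$. Neither $v_0$ nor $\vartheta$ depends on $T$ or $J$.

\medskip
\textbf{Step 3: the gain.} Let $\xi\in W/N$ have the law of the shift of $wN$ by $t$, given $\cP_t$. Up to a right translation, $a^tYa^{-t}$ is distributed in the product model as $\xi e^{\Sigma^*}$, with $\xi$ and $\Sigma^*$ independent. As $\xi$ is bounded and $\Sigma^*$ has bounded second moment, $H^*(Y_t)=O(1)$. Conditioning on $\Sigma^*$ gives
$$H^*(Y_{t+T})\ge\phi_T^N(t)-O(1).$$

Suppose that $t$ is good. If $J$ is large in terms of $T$, the central limit theorem lets us couple $\Sigma^*$ with a Gaussian vector $\mathsf G$ of the same covariance, independently of $\xi$, so that $\EE^*\|\Sigma^*-\mathsf G\|^2\le2^{-2\chi T}$. Replacing $\Sigma^*$ by $\mathsf G$ then changes the entropy by $O(1)$. Write $\mathsf G=\mathsf G_1+\mathsf G_2$ with independent summands, where $\mathsf G_1$ lies on a line $E\subset V$ and has variance at least $v_0/2k$. Condition on $\mathsf G_2$. Since $(\xi e^{\mathsf G_1})_T$ essentially determines $(\xi E)_T$,
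\begin{align*}
H^*(Y_{t+T})&\ge H^*\big((\xi E)_T\big)+H^*\big((\xi e^{\mathsf G_1})_T\mid\xi\big)-O(1)\\
&\ge\phi_T^{NE}(t)+\chi T-O(1)\ \ge\ \phi_T^N(t)+\psi_T(t)-O(1).
\end{align*}

By \eqref{E:gain}, if $T$ is large then $\psi_T(t)<c_0T$ has probability at most $\vartheta/2$ given $\cE$, for every $t$. Insert the two lower bounds into \eqref{E:model} and \eqref{E:Ychain}, and apply the ergodic theorem to $\phi_T^N$. We obtain
$$H(Y_{m'}\mid\cC)\ge\Big(\alpha+\frac{\vartheta c_0}2-\eta_T\Big)d-o(n),$$
where $\eta_T\to0$ as $T\to\infty$. Since $d$ is proportional to $n$, this contradicts \eqref{E:Yupper} for large $T$. Lemma \ref{L:main2} is proved.

\section{Proofs of Theorems \ref{T:dioph} and \ref{T:X}}\label{S:6}

For $0<\varepsilon\le\frac12$ let $R_\varepsilon=(-\varepsilon,\varepsilon)^2\times(-1,1)$, and let $K_\varepsilon$ be the set of lattices with no nonzero vector in $R_\varepsilon$. It is compact by Mahler's criterion. Put $\Lambda_{x,y}=u_{x,y,0}\ZZ^3$. The vectors of $a_\lambda^t\Lambda_{x,y}$ are
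$$\big(Q^\lambda(qx+p_1),\ Q^{1-\lambda}(qy+p_2),\ q/Q\big),\qquad Q=2^{t/(1+\lambda)},\quad q,p_1,p_2\in\ZZ.$$
Hence
\begin{equation}\label{E:dani}
c_\lambda(x,y)\ge\varepsilon\quad\Longrightarrow\quad a_\lambda^t\Lambda_{x,y}\in K_\varepsilon\ \text{ for all }t\ge0.
\end{equation}
Estimates related to the next lemma, for a fixed weight, can be found in \cite{Si,KMi}. We need a constant that does not depend on the weight.

\begin{lemma}\label{L:defect}
There is an absolute constant $C$ such that $\delta(\lambda,K_\varepsilon)\ge\varepsilon^2/C$ for all $\lambda\in(\frac12,1)$ and $\varepsilon\in(0,\frac12]$.
\end{lemma}

\begin{proof}
In this proof unmarked constants are absolute. We use two known facts.
\begin{itemize}
\item[(a)] The set of lattices with no nonzero vector in a given set of volume $\mathsf V$ has Haar measure $O(1/\mathsf V)$ \cite[Theorem 2.2]{AM}.
\item[(b)] Let $\Lambda\in X$ and $g\in G$, and let $\Omega$ be a ball in $U\cong\RR^3$. Suppose that for each subgroup of $\Lambda$ of rank $1$ or $2$, the supremum over $u\in\Omega$ of the covolume of its image under $gu$ is at least $1$. Then the proportion of $u\in\Omega$ for which $gu\Lambda$ has a nonzero vector shorter than $\eta$ is $O(\eta^c)$, for an absolute $c>0$ \cite[Theorem 5.2]{KM}.
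\end{itemize}
Write $a=a_\lambda$ and $T=\lceil A\varepsilon^{-2}\rceil$, with $A$ a large constant. It suffices to show that $\mathcal N_{3T}\le2^{6T-1}$. Let $X_\eta$ be the set of lattices with no nonzero vector shorter than $\eta$.

Fix a small constant $c_1>0$. The set $\bigcup_{t=0}^Ta^{-t}(\frac12c_1R_\varepsilon)$ has volume $\gg\varepsilon^2T\ge A$. If $q$ is lower triangular and near $1$, then $a^tq^{-1}a^{-t}$ maps $\frac12R_\varepsilon$ into $R_\varepsilon$ for all $t\ge0$. For $\Lambda'\in X_\eta$ and $v$ in a fixed bounded subset of $U$, the map $(q,v)\mapsto qv\Lambda'$ has multiplicity $O_\eta(1)$ and Jacobian $\asymp1$. So by (a), the set of such $v$ with
\begin{equation}\label{E:miss}
a^tv\Lambda'\cap c_1R_\varepsilon=\{0\}\qquad\text{for }0\le t\le T
\end{equation}
has volume $O_\eta(1/A)$.

Now fix $\Lambda$, and let $\mathcal S$ be the set of $u\in B$ with $a^tu\Lambda\in K_\varepsilon$ for $t\le3T$. We may assume that $\mathcal S\ne\varnothing$. Then all subgroups of $\Lambda$ of rank $1$ or $2$ have covolume $\gg\varepsilon^2$. Under $a^Tu$, with a suitable $u\in B$, any such covolume is multiplied by a factor $\gg2^{T/3}$. So (b) applies with $g=a^T$ if $A$ is large.

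Choose a maximal set of points $u_j\in\mathcal S$ such that the $a^Tu_ja^{-T}$ are $1$-separated. There are $O(2^{2T})$ of them, and the sets $a^{-T}Ba^Tu_j$ cover $\mathcal S$. By (b), only $O(\eta^c2^{2T})$ of the lattices $\Lambda_j=a^Tu_j\Lambda$ lie outside $X_\eta$. Each of the corresponding sets is covered by $O(2^{4T})$ translates of $a^{-3T}Ba^{3T}$.

If $\Lambda_j\in X_\eta$, we have to cover the set of $v\in B$ with $a^tv\Lambda_j\in K_\varepsilon$ for $t\le2T$. For such $v$, every point of $a^{-2T}Ba^{2T}v$ satisfies \eqref{E:miss} with $\Lambda'=\Lambda_j$. Indeed, for $t\le T$ the perturbation is some $u_{x,y,z}$ with $z=O(1)$ and $x,y=O(2^{-T/2})=O(\varepsilon)$, and $c_1$ is small. Comparing volumes, we see that $O_\eta(2^{4T}/A)$ translates suffice. Altogether
$$\mathcal N_{3T}\le\big(O(\eta^c)+O_\eta(1/A)\big)2^{6T}.$$
Take $\eta$ small and then $A$ large.
\end{proof}

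We need Theorem \ref{T:slice} in a form that is stable under perturbation. For each large $n$ there is a neighborhood $\cO$ of $1$ in $G$ such that, for all $\Lambda_1,\dots,\Lambda_k$, the set
\begin{equation}\label{E:stable}
\big\{s\in[0,1):a_{\lambda_i}^lu_{s,0,0}\Lambda_i\in\cO K_i\text{ for all $i$ and }l=0,\dots,n\big\}
\end{equation}
meets at most $3\cdot2^{\sigma n}$ dyadic intervals of length $2^{-n}$. Otherwise let $\cO$ shrink to $1$, and pass to a subsequence along which the $\Lambda_i$ converge and the intervals are fixed. The limit contradicts Theorem \ref{T:slice}. The statement is trivially true also for $k=0$ and $\sigma>1$.

\begin{proof}[Proof of Theorem \ref{T:dioph}]
Let $C$ be as in Lemma \ref{L:defect}. Fix distinct weights $\lambda_1,\dots,\lambda_k\in(\frac12,1)$, numbers $\varepsilon_i\in(0,\frac12]$, and $\sigma>(1-\sum\varepsilon_i^2/C)_+$. Take $n$ and $\cO$ as in \eqref{E:stable} for $K_i=K_{\varepsilon_i}$.

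Let $D$ be a large multiple of $n$, and let $\lambda_i''$ be close to $\lambda_i$. Consider the points $(x,y)$ such that, for each $i$, we have $c_{\lambda_i'}(x,y)\ge\varepsilon_i$ for some $\lambda_i'$ within $D^{-2}$ of $\lambda_i''$. Suppose that such a point lies in a dyadic square of side $2^{-t}$ with lower left corner $(x_0,y_0)$, where $t\le D$. Write $a,a',a''$ for $a_{\lambda_i},a_{\lambda_i'},a_{\lambda_i''}$, and put $\Lambda_i=a''^t\Lambda_{x_0,y_0}$ and $s=2^t(x-x_0)$. Then for $0\le l\le n$,
$$a^lu_{s,0,0}\Lambda_i=\big(a^lu_{0,\eta,0}a^{-l}\big)(aa'^{-1})^l(a''a'^{-1})^t\cdot a'^{t+l}\Lambda_{x,y},\qquad|\eta|\le2^{-p(\lambda_i'')t}.$$
By \eqref{E:dani}, this lies in $\cO K_i$ if $t\ge t_0$, $D$ is large, and $\lambda_i''$ lies in a small fixed neighborhood of $\lambda_i$. Here $t_0$ and the neighborhood do not depend on $D$. So, within the square, the $x$-coordinates of our points meet at most $3\cdot2^{\sigma n}$ dyadic intervals of length $2^{-t-n}$.

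Since $c_\lambda(x,y)=c_{1-\lambda}(y,x)$, a second family of weights in $(0,\frac12)$ restricts the $y$-coordinates in the same way, with an exponent $\sigma'$ and the same large $n$. Iterating in $t$, we see that the points of a unit square which satisfy both sets of conditions meet $O\big((9\cdot2^{(\sigma+\sigma')n})^{D/n}\big)$ dyadic squares of side $2^{-D}$.

The number of choices of the $\lambda''_i$ needed to exhaust the neighborhoods is polynomial in $D$. Hence the points of a unit square which satisfy the conditions for \textsl{some} weights in these neighborhoods form a set of upper box dimension at most $\sigma+\sigma'+4/n$.

Now let $\eta>0$. If $\Sigma^+(x,y)\ge s^+$, then there are finitely many (possibly zero) distinct weights $\lambda_i$ and positive rationals $\varepsilon_i\le c_{\lambda_i}(x,y)$ with $\sum\varepsilon_i^2>s^+-\eta$. The same holds for $\Sigma^-$. For each choice of rationals, the space of tuples of distinct weights is covered by countably many neighborhoods as above, with $4/n<\eta$. So the set in the theorem is a countable union of sets of upper box dimension at most $(1-s^+/C)_++(1-s^-/C)_++O(\eta)$. Let $\eta\to0$.
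\end{proof}

\begin{proof}[Proof of Theorem \ref{T:X}]
Let $\sigma>(1-\sum\delta_i)_+$, and take $n$ and $\cO$ as in \eqref{E:stable}. The set in question is compact, so we may work near a point $\Lambda_0$. Write nearby points as $qu_{x,y,z}\Lambda_0$, where $q$ is lower triangular and so close to $1$ that $a_{\lambda_i}^tqa_{\lambda_i}^{-t}$ stays as close to $1$ as we wish for all $t\ge0$.

Fix $(y_0,z_0)$, and consider the points of the set with $(y,z)$ within $2^{-D}$ of it. Suppose that $x$ lies in a dyadic interval $[x_0,x_0+2^{-t})$, where $t\le D-t_0$ and $t_0$ is a large constant. Then $s=2^t(x-x_0)$ belongs to the set \eqref{E:stable} with $\Lambda_i=a_{\lambda_i}^tu_{x_0,y_0,z_0}\Lambda_0$. Iterating, we see that these $x$ meet $O\big((3\cdot2^{\sigma n})^{D/n}\big)$ dyadic intervals of length $2^{-D}$. The seven remaining coordinates contribute a factor $O(2^{7D})$. So the upper box dimension is at most $7+\sigma+2/n$. Let $n\to\infty$ and then decrease $\sigma$.
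\end{proof}

\section{Generalizations}\label{S:7}

Theorem \ref{T:slice} concerns the direction that is expanded fastest. This is why Theorem \ref{T:dioph} needs weights on both sides of $\frac12$ to reach dimension zero; from $\Sigma^+\ge C$ alone we only get dimension at most $1$. A version of Theorem \ref{T:slice} for the groups $\{u_{0,s,0}\}$, which are not normal in $U$, should remove this restriction.

We have also not proved a converse to Corollary \ref{C:finite}. The measure of $X\smallsetminus K_\varepsilon$ is of order $\varepsilon^2$, which suggests that the exponent $2$ is the right one. We expect the following zero-full law.

\begin{conj}
Let $\lambda_i\in(0,1)$ be distinct and let $\varepsilon_i>0$. The set of $(x,y)$ with $\liminf_ic_{\lambda_i}(x,y)/\varepsilon_i>0$ has Hausdorff dimension $2$ if $\sum\varepsilon_i^2<\infty$, and $0$ otherwise.
\end{conj}

Corollary \ref{C:finite}(ii) is the divergence half of this statement for sequences that are symmetric about $\frac12$. Finally, our method needs positive entropy, and says nothing about an individual pair. If $\min\{\Sigma^+,\Sigma^-\}$ were finite for every pair, Littlewood's conjecture would follow.

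\begin{thebibliography}{WuC}

\bibitem[An]{An} J. An, \textit{2-dimensional badly approximable vectors and Schmidt's game}, Duke Math. J. 165 (2016).

\bibitem[AGK]{AGK} J. An, L. Guan and D. Kleinbock, \textit{Bounded orbits of diagonalizable flows on $\SL_3(\RR)/\SL_3(\ZZ)$}, Int. Math. Res. Not. (2015); arXiv:1501.05409.

\bibitem[AM]{AM} J. Athreya and G. Margulis, \textit{Logarithm laws for unipotent flows, I}, J. Mod. Dyn. 3 (2009).

\bibitem[BPV]{BPV} D. Badziahin, A. Pollington and S. Velani, \textit{On a problem in simultaneous Diophantine approximation: Schmidt's conjecture}, Ann. of Math. 174 (2011).

\bibitem[BHR]{BHR} B. B\'ar\'any, M. Hochman and A. Rapaport, \textit{Hausdorff dimension of planar self-affine sets and measures}, Invent. Math. 216 (2019).

\bibitem[BNY]{BNY} V. Beresnevich, E. Nesharim and L. Yang, \textit{$\Bad(w)$ is hyperplane absolute winning}, Geom. Funct. Anal. 31 (2021).

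\bibitem[CS]{CS} E. Corso and P. Shmerkin, \textit{Dynamical self-similarity, $L^q$-dimensions and Furstenberg slicing in $\RR^d$}, arXiv:2409.04608.

\bibitem[EKL]{EKL} M. Einsiedler, A. Katok and E. Lindenstrauss, \textit{Invariant measures and the set of exceptions to Littlewood's conjecture}, Ann. of Math. 164 (2006).

\bibitem[Fu]{Fu} H. Furstenberg, \textit{Intersections of Cantor sets and transversality of semigroups}, in: Problems in Analysis, Princeton Univ. Press, 1970.

\bibitem[Ho]{Ho} M. Hochman, \textit{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014).

\bibitem[HS]{HS} M. Hochman and P. Shmerkin, \textit{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012).

\bibitem[JR]{JR} T. Jordan and A. Rapaport, \textit{Dimension of ergodic measures projected onto self-similar sets with overlaps}, Proc. Lond. Math. Soc. 122 (2021).

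\bibitem[KM]{KM} D. Kleinbock and G. Margulis, \textit{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998).

\bibitem[KMi]{KMi} D. Kleinbock and S. Mirzadeh, \textit{Dimension estimates for the set of points with non-dense orbit in homogeneous spaces}, arXiv:1710.04898.

\bibitem[LY]{LY} F. Ledrappier and L.-S. Young, \textit{The metric entropy of diffeomorphisms, II}, Ann. of Math. 122 (1985).

\bibitem[Sc]{Sc} W. M. Schmidt, \textit{Open problems in Diophantine approximation}, in: Diophantine Approximations and Transcendental Numbers (Luminy, 1982), Birkh\"auser, 1983.

\bibitem[Sh]{Sh} P. Shmerkin, \textit{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. 189 (2019).

\bibitem[SU]{SU} P. Shmerkin and S. Usuki, \textit{Markov-driven self-similar measures and non-homogeneous slicing}, arXiv:2611.00962.

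\bibitem[Si]{Si} D. Simmons, \textit{A Hausdorff measure version of the Jarn\'ik--Schmidt theorem}, Math. Proc. Cambridge Philos. Soc. 164 (2018).

\bibitem[Ta]{Ta} T. Tao, \textit{Sumset and inverse sumset theory for Shannon entropy}, Combin. Probab. Comput. 19 (2010).

\bibitem[WuC]{WuC} C. Wu, \textit{Bounded orbits on homogeneous spaces and bounded geodesics on locally symmetric spaces}, arXiv:2610.24979.

\bibitem[Wu1]{Wu1} M. Wu, \textit{A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets}, Ann. of Math. 189 (2019).

\bibitem[Wu2]{Wu2} M. Wu, \textit{Projection theorems with countably many exceptions and applications to the exact overlaps conjecture}, arXiv:2503.21923.

\end{thebibliography}

\end{document}
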